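\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
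\numberwithin{equation}{section}
\title[Tangent cones of soap bubble clusters]{Uniqueness of tangent cones for soap bubble clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a {\L}ojasiewicz inequality at minimal cones whose cross-sections have triple and tetrahedral junctions. We deduce that an area-minimizing cluster in $\R^4$ has a unique tangent cone at every point, and that in $\R^{n+1}$ uniqueness holds outside a set of $(n-3)$-dimensional measure zero. We also show that the set of tetrahedral junctions is real analytic in every dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behavior of soap bubble clusters at their singular points. A minimizing cluster is a family of disjoint regions of $\R^{n+1}$ with prescribed volumes and least total interface area. Almgren \cite{Alm} proved that such clusters exist and are smooth almost everywhere. When $n=2$, Taylor \cite{Tay} proved that near each point the interface is a $C^{1,\beta}$ image of a plane, of $\bY\times\R$, or of $\bT$. Here $\bY$ consists of three rays at $120^\circ$, and $\bT$ is the cone over the edges of a regular tetrahedron. In particular the tangent cone is unique at every point. See David \cite{Dav} and Caselli-Lihn \cite{CL} for further results in dimension two.

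For $n\geq3$, Colombo-Edelen-Spolaor \cite{CES} showed that the interface decomposes as
\begin{equation}\label{eqn:strata}
M_n\cup M_{n-1}\cup M_{n-2}\cup M_{n-3}.
\end{equation}
Near the first three sets it is a $C^{1,\beta}$ image of $\R^n$, $\bY\times\R^{n-1}$, $\bT\times\R^{n-2}$ respectively, and $M_{n-3}$ is closed and $(n-3)$-rectifiable. Their theorem builds on Allard \cite{All}, Simon \cite{Si:cyl} and Naber-Valtorta \cite{NV}, and part of it had been announced by White \cite{Wh}. It leaves open whether the tangent cone is unique at points of $M_{n-3}$, and to our knowledge this has remained open even in $\R^4$. New minimizing cones do appear there, such as the cones over the $2$-skeleta of the simplex \cite{LM} and of the hypercube \cite{Bra}, and no classification is known (see \cite{SM}).

The general method for proving uniqueness without a classification is due to Simon \cite{Si:loj}, following Allard-Almgren \cite{AA} in the integrable case. It requires a cone with smooth link. For the same reason, Simon's almost-everywhere uniqueness theorem \cite{Si:rect} applies to the top-dimensional part of the singular set, which for a cluster is $M_{n-1}$. Singular links have been treated for certain cylinders by Sz\'ekelyhidi \cite{Sz}, for smoothly immersed links by Edelen-Minter \cite{EM}, and for geodesic nets in \cite{CES}; Pluda-Pozzetta \cite{PP} proved a {\L}ojasiewicz inequality for networks. The link of a minimizing cone in $\R^4$, however, is itself a soap film in $S^3$. Its sheets may be curved, and at its tetrahedral vertices only $C^{1,\beta}$ regularity is available.

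\vspace{5mm}

Our first result extends Simon's theorem to such links. By a \emph{soap film} we mean an integral varifold with bounded mean curvature, constant along each sheet, which is carried by a union of cycles (Definition \ref{def:film}). No minimizing property is assumed. Throughout the paper $n\geq3$.

\begin{theorem}\label{thm:teaser}
Let $M$ be a soap film in $B_1\subset\R^{n+1}$, and let $\bC$ be a tangent cone of $M$ at $0\in\spt M$. Suppose that at each point of $\spt\bC\setminus\{0\}$, some tangent cone of $\bC$ is a multiplicity-one copy of $\R^n$, $\bY\times\R^{n-1}$ or $\bT\times\R^{n-2}$.

Then $\bC$ is the only tangent cone of $M$ at $0$. The rescalings $r^{-1}M$ converge to $\bC$ at a rate $|\log r|^{-\gamma}$, $\gamma>0$, in the distance \eqref{eqn:dist}. There is a homeomorphism between neighborhoods of $0$ in $\spt\bC$ and in $\spt M$ which fixes $0$, is $C^1$ up to the boundary of each sheet, and has derivative tending to the identity at $0$.
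\end{theorem}

For minimizers we obtain the following. As in \cite{CES}, it also applies to homologically size-minimizing currents.

\begin{theorem}[Structure of minimizers]\label{thm:minz}
Let $M$ be the multiplicity-one varifold of a minimizing cluster in $\R^{n+1}$, or of a homologically size-minimizing $n$-current in an open subset of $\R^{n+1}$, away from its boundary. Then:
\begin{enumerate}
\item if $n=3$, then $M$ has a unique tangent cone at every point, the conclusions of Theorem \ref{thm:teaser} hold there, and $M_0$ is discrete;
\item for every $n$, the points at which $M$ has more than one tangent cone form an $\haus^{n-3}$-null set;
\item for every $n$, the set $M_{n-2}$ is a real analytic submanifold.
\end{enumerate}
\end{theorem}

Analyticity of $M_{n-1}$ is due to Kinderlehrer-Nirenberg-Spruck \cite{KNS} (see also Krummel \cite{Kr}). It was suggested in \cite[Remark 1.4]{CES} that $M_{n-2}$ might be no better than $C^{1,\beta}$, because $\bT$ has Jacobi fields with limited regularity at the vertex. Part (3) shows that these fields do not affect the regularity of the junction itself.

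\vspace{5mm}

Our starting point is an idea of Edelen-Li \cite{EL}, from their work on free-boundary minimal surfaces in polyhedral domains. They prove excess decay at each of finitely many cone models, using a Neumann eigenvalue bound for convex cones. They then join these estimates by induction on the strata, losing a bounded factor whenever the model changes. We apply this scheme to the linearized equation on a soap film. The sheets of $\bT$ are convex wedges, and the Neumann bound on the six sheets leaves room for exactly six low modes, which are the rigid motions. The induction on strata then gives a Schauder estimate in $C^{1,\alpha}$ across all the junctions.

The rest of the argument uses no second derivatives across the junctions. We parameterize nearby films so that area is an analytic functional on a $C^{1,\alpha}$ space, and carry out Simon's finite-dimensional reduction \cite{Si:loj} using only the a priori estimate. For part (2) we average the resulting inequality over nearby singular points, as in \cite{Si:rect}. Since rectifiability is already known, a short bootstrap then finishes the proof.

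We do not know whether the null set in part (2) is always empty, or whether the convergence in part (1) always occurs at a power rate.

\section{Notation and preliminaries}

\subsection{Notation}

We write $\|\cdot\|_{k}$, $[\,\cdot\,]_\alpha$, $\|\cdot\|_{k,\alpha}$ for the $C^k$ norm, the H\"older seminorm and the $C^{k,\alpha}$ norm, and indicate the domain after a semicolon. On a union of sheets they are taken on each closed sheet separately, and $D$, $\nabla$ denote derivatives along the sheets. A \emph{field} is a map to $\R^{n+1}$ which is continuous across the junctions. Constants $c$ may change from line to line.

Let $V$ be a hyperplane with unit normal $\nu$, and $I:V\to\R^{n+1}$ the inclusion. For a linear map $P:V\to\R^{n+1}$, let $\bn(P)$ be the cross product of the images of an orthonormal basis, oriented so that $\bn(I)=\nu$. Then $\bn$ is a polynomial, and the Jacobian $J=|\bn|$ is analytic near $I$.

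We will use the absorption lemma \cite[Lemma 6.1]{Giu}: if $\phi\geq0$ is bounded and $\phi(s)\leq\frac12\phi(t)+A(t-s)^{-q}$ whenever $a\leq s<t\leq b$, then $\phi(a)\leq c(q)A(b-a)^{-q}$.

\subsection{Model cones}

Take $j\in\{0,1,2\}$, and let $p_0,\ldots,p_{j+1}\in\R^{n+1}$ be the vertices of a regular simplex with unit edges. The \emph{chambers} $\Omega_a=\{z:p_a\cdot z=\max_bp_b\cdot z\}$ meet along the \emph{sheets} $S_{ab}=\Omega_a\cap\Omega_b$, which have unit normals $\nu_{ab}=p_b-p_a$. The union $K$ of the sheets is called a \emph{model cone of type $j$}. It is congruent to $\R^n$, $\bY\times\R^{n-1}$ or $\bT\times\R^{n-2}$, and the Euclidean factor is its \emph{spine}. The sheets of $\bT$ are wedges of angle
\[
\omega=\arccos(-1/3)<2\pi/3.
\]

The type of a point $z\in K$ is the type of the tangent cone of $K$ at $z$. Let $d(z)\leq\infty$ be the distance from $z$ to the points of higher type. There is an absolute constant $b\in(0,1)$ such that
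\begin{equation}\label{eqn:conical}
\text{in $B_{b\,d(z)}(z)$, $K$ coincides with a model cone centered at $z$.}
\end{equation}

We compute the second variation with the paired calibration of Lawlor-Morgan \cite{LM}.

\begin{lemma}\label{lem:second-var}
If $X,Y$ are Lipschitz fields on $K$ and $Y$ has compact support, then
\[
\int_KDJ(I)[DY]=0,\qquad\int_KD^2J(I)[DX,DY]=\int_K\nabla(X\cdot\nu)\cdot\nabla(Y\cdot\nu).
\]
\end{lemma}

\begin{proof}
After cutting off $X$ and polarizing, we can assume $X=Y$. Integrate over a ball containing $\spt Y$. The quantity $\sum_{a<b}\int_{S_{ab}}\nu_{ab}\cdot\bn(I+tDY)$ is minus the sum of the fluxes of the constant vectors $p_a$ through $(\id+tY)(\del\Omega_a)$. By Stokes' theorem it is independent of $t$. At $I+tDY$ we also have
\[
J-\nu\cdot\bn=\tfrac12J\,|\nu-\bn/J|^2=\tfrac12t^2|\nabla(Y\cdot\nu)|^2+O(t^3).
\]
Integrating proves both formulas.
\end{proof}

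\subsection{Soap films}

We refer to \cite{Si:gmt} for varifolds. Given an $n$-varifold $M$ we write $\mu_M$ for its mass measure, $\nu$ for a choice of unit normal, and $M_{z,r}=r^{-1}(M-z)$. We set $\theta_M(z,r)=r^{-n}\mu_M(B_r(z))$ and $\theta_M(z)=\lim_{r\to0}\theta_M(z,r)$.

\begin{definition}\label{def:film}
A \emph{soap film} in an open set $U$ is an integral $n$-varifold $M$ in $U$ with no generalized boundary, such that:
\begin{enumerate}
\item $\Lambda_M:=\|H_M\|_{L^\infty}<\infty$, and each component of the regular set is a smooth hypersurface of constant mean curvature;
\item $M$ has a cycle structure \cite[Definition 3.4]{CES}: up to a null set, the set carrying $M$ is the union of the sets carrying countably many integral $n$-currents without boundary in $U$.
\end{enumerate}
\end{definition}

A \emph{chart} of a varifold $M$ is a field $\phi$, defined on a ball in a translated model cone, which is $C^{1,\beta}$ on each closed sheet and whose image is a relatively open subset of $\spt M$ of multiplicity one. We require $|D\phi-I|$ to be less than a small dimensional constant, so that $\phi$ is bi-Lipschitz. In a chart the first variation formula holds for Lipschitz test fields, as one sees by extending and mollifying them.

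The derivative $D\phi(z)$ is a sheetwise linear homeomorphism onto the tangent cone of $M$ at $\phi(z)$. If $M$ has bounded mean curvature, this cone is stationary. Its sheets therefore meet at $120^\circ$, and it is a model cone of the same type as $z$. Composing $\phi$ with $D\phi(z)^{-1}$ gives a chart centered at $\phi(z)$ whose derivative there is $I$.

We use the $\eps$-regularity theorems of Allard \cite{All} for type $0$, Simon \cite{Si:cyl} for type $1$, and Colombo-Edelen-Spolaor \cite[Theorems 3.1, 3.5]{CES} for type $2$. In each of them the size of the perturbation is controlled by the excess, so they take the following form.

\begin{theorem}[\cite{All,Si:cyl,CES}]\label{thm:eps}
There is a $\beta(n)\in(0,1)$ with the following property. Let $M_k$ be soap films in $B_1$ with $\Lambda_{M_k}\to0$, converging as varifolds to a multiplicity-one model cone $K$. Then for large $k$ there is a chart $\phi_k$ of $M_k$, defined on $K\cap B_{1/4}$ and covering $\spt M_k\cap B_{1/8}$, and $\|\phi_k-\id\|_{1,\beta}\to0$.
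\end{theorem}

We fix from now on an exponent $0<\alpha<\min\{\beta,1/2\}$.

\subsection{Plateau cylinders}\label{sec:cylinders}

Write $z=(x,y)\in\R^{l+1}\times\R^m$, where $l+m=n$, $l\geq3$ and $m\geq0$. We call $\{0\}\times\R^m$ the \emph{axis}, and write $\nu_y$ for the component of $\nu$ along it.

\begin{definition}
A \emph{Plateau cylinder} is a non-zero stationary cone $\bC=\bC_0\times\R^m$ with the following properties. It is a limit in $B_{256}$ of soap films $M_k$ with $\Lambda_{M_k}\to0$. At each point of its support off the axis, one of its tangent cones is a multiplicity-one model cone.
\end{definition}

Let $M_k\to\bC$ be any such sequence, and take $z\in\spt\bC\cap B_{256}$ off the axis. In a suitable small ball about $z$, $\bC$ is as close to a model cone as we like, and hence so is $M_k$ for large $k$. By Theorem \ref{thm:eps}, the $M_k$ are covered near $z$ by charts with a common domain and bounded $C^{1,\beta}$ norm. A subsequence converges in $C^{1,\alpha}$ to a chart of $\bC$. In particular $\bC$ is covered by charts off the axis, and we identify it with its support.

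\section{Main theorem}

Our main estimate says that, near a Plateau cylinder, the density ratio of a soap film is determined to better than first order by its failure to be a cylinder.

Fix a smooth non-increasing function $\varrho$ of $|z|$, constant on $B_{1/2}$ and supported in $B_1$, with $-\int\varrho'(s)s^nds=1$. Then $\int\varrho\,d\mu_M$ is an average of $\theta_M(0,s)$ over $s\in[1/2,1]$. Define
\[
\psi(M)=\Lambda_M+\int_{B_{128}}(z\cdot\nu)^2+|\nu_y|^2\,d\mu_M.
\]

\begin{theorem}[{\L}ojasiewicz inequality]\label{thm:main}
Let $\bC$ be a Plateau cylinder. There are $p(\bC)\in(1,2)$ and $c(\bC)$ so that the following holds. If $M$ is a soap film in $B_{256}$ which is sufficiently varifold close to $\bC$, and $\Lambda_M$ is sufficiently small, then
\begin{equation}\label{eqn:main}
\Big|\int\varrho\,d\mu_M-\theta_\bC(0)\Big|^p\leq c\,\psi(M).
\end{equation}
\end{theorem}

\begin{remark}
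The point is that $p<2$. We do not assume that $\bC_0$ is polyhedral or integrable, and we assume nothing about the singularities of $M$ near the axis.
\end{remark}

\subsection{Outline of proof}

The proof has three steps.

\textbf{Step 1: The linear estimate.} In Section \ref{sec:jacobi} we show that homogeneous Jacobi fields of degree less than $3/2$ on a model cone are sheetwise affine. This gives excess decay in any ball where the film is conical. In Section \ref{sec:decay} we join these estimates across the three cone types and obtain a Schauder estimate.

\textbf{Step 2: Parameterization.} A film near $\bC$ is not a normal graph, since its junctions move. In Section \ref{sec:param} we first move the tetrahedral junctions, then the triple junctions, and then the sheets. This singles out a linear space of fields in which the normal component controls the whole field. The Schauder estimate transfers to this space.

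\textbf{Step 3: Reduction to finite dimensions.} In Section \ref{sec:loj} we differentiate the equation along dilations and along the axis. This shows that, off the axis, $M$ is within $c\psi^{1/2}$ of a cylinder in $C^{1,\alpha}$. Density is an analytic function on the space of cylinders, and \eqref{eqn:main} reduces to the classical {\L}ojasiewicz inequality.

Sections \ref{sec:unique}--\ref{sec:minz} contain the applications.

\section{Eigenvalues and Jacobi fields}\label{sec:jacobi}

Fix a model cone $K$. Consider families $v=(v_{ab})$, where $v_{ab}=-v_{ba}$ is a function on $S_{ab}$. We call $v$ \emph{compatible} if it is locally $W^{1,2}$ on each closed sheet and its traces satisfy
\[
v_{ab}+v_{bc}+v_{ca}=0\quad\text{on }\Omega_a\cap\Omega_b\cap\Omega_c.
\]
For instance $Y\cdot\nu$ is compatible for any Lipschitz field $Y$. Since the $p_a$ are affinely independent, the sheetwise constant compatible families are exactly the $e\cdot\nu$ with $e$ a constant vector.

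A compatible $v$ is a \emph{Jacobi field} if $\int\nabla v\cdot\nabla\zeta=0$ for all compatible $\zeta$ with compact support. If $A$ is skew-symmetric, then $(e+Az)\cdot\nu$ is a Jacobi field. Indeed it is sheetwise affine, and at a triple junction its conormal derivatives on $S_{ab},S_{bc},S_{ca}$ are equal, so the boundary terms cancel.

The next lemma is the counterpart of \cite[Proposition 5.3]{EL}. Jacobi fields of degree one on these cones were classified in \cite{Si:cyl,CES}.

\begin{lemma}\label{lem:jacobi}
Let $h$ be a Jacobi field of finite energy on $K\cap B_1$. There is a sheetwise affine Jacobi field $\ell$ such that
\[
\int_{K\cap B_r}|\nabla(h-\ell)|^2\leq r^{n+1}\int_{K\cap B_1}|\nabla h|^2\quad\forall\,0<r\leq1.
\]
\end{lemma}

\begin{proof}
The compatible $W^{1,2}$ families on $K\cap S^n$ embed compactly and densely in $L^2$. So the Dirichlet form has an orthonormal eigenbasis $\varphi_i$, with eigenvalues $\lambda_i=\gamma_i(\gamma_i+n-2)\to\infty$, where $\gamma_i\geq0$. Testing with radial multiples of $\varphi_i$ shows that $c_i(r)=\int h(r\,\cdot)\varphi_i$ solves
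\[
c_i''+(n-1)c_i'/r-\lambda_ic_i/r^2=0.
\]
Finite energy excludes the singular solution. Thus $h=\sum b_ir^{\gamma_i}\varphi_i$. Each term is a Jacobi field, the gradients of the terms are orthogonal on each $B_r$, and their energies scale like $r^{n-2+2\gamma_i}$. In particular no non-zero Jacobi field is homogeneous of negative degree. It remains to show that a homogeneous Jacobi field $h$ of degree $\gamma<3/2$ is sheetwise affine.

Suppose first that $h$ is invariant along the spine. For type $0$ it is constant, and for type $1$ it is harmonic on three rays, hence affine. For type $2$, $\gamma^2$ is an eigenvalue of the Dirichlet form on the six arcs of $\bT\cap S^2$. A family with mean zero on every arc has Rayleigh quotient at least $(\pi/\omega)^2>9/4$, the first non-zero Neumann eigenvalue of an arc. Hence the eigenfunctions with eigenvalue below $9/4$ span a space of dimension at most $6$. No non-zero infinitesimal rigid motion of $\R^3$ is tangent to $\bT$, so the rigid motions already give six independent eigenfunctions, with eigenvalues $0$ and $1$. Thus $h$ comes from a rigid motion.

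In general, let $y_i$ be coordinates on the spine. By difference quotients and the Caccioppoli inequality, the derivatives of $h$ in the $y_i$ are Jacobi fields. The second derivatives have negative degree, so they vanish. Therefore $\del_{y_i}h$ is invariant along the spine, and so is sheetwise affine of degree $\gamma-1<1/2$. This forces $\del_{y_i}h=e_i\cdot\nu$, where $e_i$ is a constant vector orthogonal to the spine, and $e_i=0$ unless $\gamma=1$. Now $\sum y_ie_i\cdot\nu$ is the Jacobi field of a rotation. Subtracting it reduces us to the invariant case.
\end{proof}

Our equations will be tested against vector fields, so we need to lift compatible families to fields.

\begin{lemma}\label{lem:lift}
Let $\zeta$ be compatible and vanish outside $B_r$. Then $\zeta=Y\cdot\nu$, where $Y$ vanishes outside $B_r$, is a $W^{1,2}$ limit of Lipschitz fields, and satisfies
\[
r^{-1}\|Y\|_{L^2}+\|DY\|_{L^2}\leq c(n)\|\nabla\zeta\|_{L^2}.
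\]
\end{lemma}

\begin{proof}
For type $0$ take $Y=\zeta\nu$. For type $1$, identify the three sheets by rotations about the spine, and take on each of them
\begin{equation}\label{eqn:lift}
Y=\tfrac23(\zeta_{01}\nu_{01}+\zeta_{12}\nu_{12}+\zeta_{20}\nu_{20})^{\top}+\zeta\nu,
\end{equation}
where $\top$ is the projection to the sheet in question. By compatibility, the three traces all equal $\frac23(\zeta_{01}\nu_{01}+\zeta_{12}\nu_{12}+\zeta_{20}\nu_{20})$.

For type $2$, use coordinates $(s,\vartheta,y)$, where $s$ is the distance to the spine and $\vartheta\in\bT\cap S^2$. Let $e(s,y)\cdot\nu$, with $e\in\R^3$, be the $L^2$ projection of $\zeta(s,\cdot,y)$ onto the sheetwise constant compatible families. Put $\zeta'=\zeta-e\cdot\nu$. Then $\|De\|_{L^2}\leq c\|\nabla\zeta\|_{L^2}$. Since we have projected off the kernel of the Dirichlet form on $\bT\cap S^2$, also $\|\zeta'/s\|_{L^2}\leq c\|\nabla\zeta\|_{L^2}$.

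For each of the four triple junctions, form the first term of \eqref{eqn:lift} from $\zeta'$, identifying the three adjacent sheets by rotations about that junction. Multiply it by a cutoff in $\vartheta$ which is $1$ at the junction and vanishes beyond the midpoints of the arcs. Let $Y$ be the sum of these four terms and $e+\zeta'\nu$. The traces of $Y$ match, $Y\cdot\nu=\zeta$, and the derivatives of the cutoffs are controlled by $\|\zeta'/s\|_{L^2}$.

In all cases $Y$ vanishes outside $B_r$, and its $L^2$ bound follows from the Poincar\'e inequality. To approximate $Y$, truncate its components and cut off near the points of type $2$, which have zero capacity. Near a triple junction, split what remains into its mean over the three sheets and a part with zero trace. Each of these is a limit of Lipschitz fields.
\end{proof}

\section{Excess decay across cone models}\label{sec:decay}

In this section $K$ is any translate of a model cone with $0\in K$. We say that $v$ \emph{solves with data $(f,g)$} in an open subset of $K$ if $v$ is compatible and sheetwise $C^{1,\alpha}$, $f$ is bounded, $g$ is sheetwise $C^{0,\alpha}$, and
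\begin{equation}\label{eqn:linear}
\int_K\nabla v\cdot\nabla(Y\cdot\nu)=\int_Kf\cdot Y+g\cdot DY
\end{equation}
for every Lipschitz field $Y$ with compact support in that subset.

\begin{prop}[Schauder estimate]\label{prop:schauder}
If $v$ solves with data $(f,g)$ in $K\cap B_1$, then
\[
[\nabla v]_{\alpha;K\cap B_{1/16}}\leq c(n,\alpha)N,\qquad N:=\|\nabla v\|_{L^2}+\|f\|_{L^\infty}+\|g\|_{0,\alpha}.
\]
\end{prop}

Call $(\ell,g_0)$ an \emph{affine pair} in $B_r(z)$ if $\ell$ is sheetwise affine, $g_0$ is sheetwise constant, and $\ell$ solves with data $(0,g_0)$ in $K\cap B_r(z)$. Our excess is the following infimum over these pairs:
\[
E(z,r)=\inf\Big\{r^{-n/2}\|\nabla(v-\ell)\|_{L^2(K\cap B_r(z))}+\sup_{K\cap B_r(z)}|g-g_0|\Big\}.
\]
Affine pairs restrict to smaller balls, and $(0,0)$ is one of them. So for $B_r(z)\subset B_R(z')\subset B_1$ we have
\begin{equation}\label{eqn:recenter}
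E(z,r)\leq(R/r)^{n/2}E(z',R),\qquad E(z,r)\leq r^{-n/2}N.
\end{equation}

We first prove decay while the model is fixed, by Campanato's comparison argument.

\begin{lemma}\label{lem:decay}
Suppose that in $B_R(z)\subset B_1$, $K$ coincides with a model cone centered at $z$. Then
\[
E(z,r)\leq c(r/R)^\alpha E(z,R)+cr^\alpha N\quad\forall\,0<r\leq R.
\]
\end{lemma}

\begin{proof}
Rescale so that $z=0$ and $R=1$, and subtract a nearly optimal affine pair. It then suffices to prove $E(0,r)\leq cr^\alpha N$, with $N$ computed from the new $v,f,g$.

Blowing up \eqref{eqn:linear} at $0$ shows that the sheetwise Taylor polynomial of $v$ forms an affine pair with $g(0)$. Affine pairs form a finite-dimensional vector space, so there is also a pair $(\ell_0,g(0))$ with $|\nabla\ell_0|\leq c|g(0)|$. Subtracting it, we can assume $g(0)=0$ on every sheet.

Let $\mathsf{e}(r)$ be the infimum of $\|\nabla(v-\ell)\|_{L^2(K\cap B_r)}$ over sheetwise affine Jacobi fields $\ell$. Given $r<1$, let $h$ minimize the Dirichlet energy among compatible families which equal $v$ outside $B_r$. Apply Lemma \ref{lem:lift} to $v-h$, and insert the resulting $Y$ in \eqref{eqn:linear}. This gives $\|\nabla(v-h)\|_{L^2}\leq cr^{n/2+\alpha}N$. Each $h-\ell$ is a Jacobi field in $B_r$, with no more energy there than $v-\ell$. So Lemma \ref{lem:jacobi} gives
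\[
\mathsf{e}(\tau r)\leq\tau^{(n+1)/2}\mathsf{e}(r)+cr^{n/2+\alpha}N\quad\forall\,0<\tau<1.
\]
Since $\alpha<1/2$, iteration yields $\mathsf{e}(r)\leq cr^{n/2+\alpha}N$. Finally $|g|\leq r^\alpha N$ on $B_r$.
\end{proof}

We now pass between models, following the scheme of \cite[Section 7]{EL}.

\begin{proof}[Proof of Proposition \ref{prop:schauder}]
We prove the following for $j=2,1,0$ in turn: if $z\in K\cap B_{(j+1)/8}$ has type $j$, then
\begin{equation}\label{eqn:campanato}
E(z,r)\leq cr^\alpha N\quad\forall\,0<r\leq1/2.
\end{equation}
Let $d=d(z)$. If $d\geq1/8$, which includes the case $j=2$, use \eqref{eqn:recenter} for $r\geq b/8$. For smaller $r$ use \eqref{eqn:conical} and Lemma \ref{lem:decay}.

Otherwise there is a point $z'\in B_{(j+2)/8}$ of higher type with $|z-z'|=d$, and \eqref{eqn:campanato} holds at $z'$ by induction. For $bd\leq r\leq3/8$, \eqref{eqn:recenter} gives
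\[
E(z,r)\leq(1+1/b)^{n/2}E(z',r+d)\leq cr^\alpha N.
\]
Larger $r$ are covered by \eqref{eqn:recenter}, and smaller $r$ by Lemma \ref{lem:decay} with $R=bd$. This proves \eqref{eqn:campanato}.

Each sheet $S$ is convex, and $\haus^n(S\cap B_r(z))\geq r^n/c$ for $z\in S$. The Proposition now follows from \eqref{eqn:campanato} and Campanato's characterization of H\"older continuity, applied on each sheet.
\end{proof}

\section{Parameterization over a Plateau cylinder}\label{sec:param}

Fix a Plateau cylinder $\bC=\bC_0\times\R^m$. Constants may now depend on $\bC$. Let $\Sigma=\bC_0\cap S^l$, and set
\[
U_\rho=\{(e^t\xi,y):\xi\in\Sigma,\ |t|<\rho,\ |y|<\rho\}.
\]
A \emph{slice} is a copy of $\Sigma$ obtained by fixing $(t,y)$.

Let $\Sigma_j$ be the completion, in the intrinsic metric, of the set of points of $\Sigma$ of type $j$. The radial direction is tangent to every stratum of $\bC$. So the charts of $\bC$ show that $\Sigma_j$ is a compact $C^{1,\beta}$ manifold with corners of codimension at most two, immersed in $S^l$. Its boundary lies over points of higher type.

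Choose a linear operator $\cE_j$ which extends functions from $\del\Sigma_j$ to $\Sigma_j$, as follows. In a coordinate box at a corner $\{s_1,s_2\geq0\}$, extend $u$ by
\begin{equation}\label{eqn:coons}
u(s_1,0,w)+u(0,s_2,w)-u(0,0,w).
\end{equation}
In a box at a boundary face $\{s_1\geq0\}$ use $u(0,w)$, and in an interior box use $0$. Combine these with a partition of unity. Then $\cE_j$ is a finite sum of pull-backs by $C^{1,\beta}$ maps, multiplied by $C^{1,\beta}$ functions. It is therefore bounded in $C^0$, $C^1$, $C^{1,\alpha}$ and $C^{1,\beta}$, also when applied slice by slice on $U_\rho$. We write $\cE_jX$ for the extension of $X|_{\del\Sigma_j}$.

On $\Sigma_j$, let $\pi_j$ be the orthogonal projection of $\R^{l+1}$ onto the normal space of the corresponding stratum of $\bC_0$. It has rank $j+1$, and is only known to be $C^{0,\beta}$. Choose a $C^{1,\beta}$ family of orthogonal projections $N_j$ with $|N_j-\pi_j|\leq\eta$, where $\eta$ is fixed in Lemma \ref{lem:gauge}.

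\begin{definition}
$\cG(U_\rho)$ is the space of sheetwise $C^{1,\alpha}$ fields $X:U_\rho\to\R^{l+1}\times\{0\}$ which satisfy, on every slice,
\begin{equation}\label{eqn:gauge}
X=(1-N_j)\cE_jX+N_jX\quad\text{on }\Sigma_j,\quad j=0,1,2.
\end{equation}
\end{definition}

Condition \eqref{eqn:gauge} is linear. It is preserved by dilations, by translations along the axis, and by multiplication with functions of $(|x|,y)$.

\begin{lemma}\label{lem:gauge}
If $\eta$ is small, then for $X\in\cG(U_\rho)$ and $1\leq\rho\leq4$ we have
\begin{equation}\label{eqn:gauge-est}
\|X\|_0\leq c\|X\cdot\nu\|_0,\qquad[DX]_\alpha\leq c\big([\pi_0DX]_\alpha+\|X\|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
Summing over adjacent sheets, we have $\pi_1=\frac23\sum\nu\otimes\nu$ and $\pi_2=\frac12\sum\nu\otimes\nu$. Hence \eqref{eqn:gauge} gives, on each slice,
\[
\sup_{\Sigma_j}|X|\leq c\sup_{\del\Sigma_j}|X|+c\|X\cdot\nu\|_0+\eta\|X\|_0,
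\]
with $c$ independent of $\eta$. Apply this for $j=2,1,0$ and absorb the last term.

For the second estimate, let $s_j$ be the H\"older seminorm of the derivative of $X$ along the stratum of type $j$, and put $s_3=0$. Differentiate \eqref{eqn:gauge} along that stratum, and then write $N_jDX=\pi_jDX+(N_j-\pi_j)DX$. All terms in which a derivative or a difference falls on a coefficient are bounded by $c(\eta)\|X\|_1$. Therefore
\[
s_j\leq cs_{j+1}+c[\pi_0DX]_\alpha+c\eta[DX]_\alpha+c(\eta)\|X\|_1,
\]
and we conclude in the same way.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $\delta>0$. If a soap film $M$ is close enough to $\bC$ in $B_{256}$, and $\Lambda_M$ is small enough, then there is an $X\in\cG(U_4)$ with $\|X\|_{1,\alpha}\leq\delta$ and the following property. The map $\id+X$ is bi-Lipschitz from $U_4$ onto a relatively open, multiplicity-one subset of $\spt M$, which contains every $(x,y)\in\spt M$ with $|\log|x||\leq3$ and $|y|\leq3$.
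\end{lemma}

\begin{proof}
It suffices to treat a subsequence of any sequence $M_k\to\bC$ with $\Lambda_{M_k}\to0$. By Section \ref{sec:cylinders}, we can cover $\overline{U_5}$ by finitely many charts $\phi$, each a limit of charts $\phi_k$ of $M_k$ which are bounded in $C^{1,\beta}$. We define $\Psi_k=\id+X_k$ on the points of type $j=2,1,0$ in turn. At each stage $X_k$ will be bounded in $C^{1,\beta}$ and tend to $0$ uniformly, and $\Psi_k$ will map each stratum locally onto the corresponding stratum of $M_k$.

Suppose this is done for types above $j$. Let $P$ be a closed face of type $j$ in the domain of a chart, that is, a sheet, a triple junction or the spine. Extend $\phi_k|_P$ to the affine span of $P$ by higher-order reflection. The images are submanifolds $\tilde P_k$ of codimension $j+1$, bounded in $C^{1,\beta}$. For $z\in\phi(P)$ and large $k$, the affine space
\[
z+\cE_jX_k(z)+\operatorname{range}N_j
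\]
is transverse to $\tilde P_k$, and meets it in exactly one point $\Psi_k(z)$ near $z$. Then \eqref{eqn:gauge} holds, and the bounds on $X_k$ follow from the implicit function theorem.

On $\phi(\del P)$ the point $z+\cE_jX_k(z)$ already lies in $\phi_k(\del P)$, so the new definition agrees with the old one. The map $\phi_k^{-1}\circ\Psi_k\circ\phi$ is $C^1$ close to the identity on the convex set $P$, and takes $\del P$ onto $\del P$. By invariance of domain it takes $P$ onto $P$, away from the edge of the chart. Thus $\Psi_k(z)$ lies in $\phi_k(P)$ itself, and so depends on neither the extension nor the chart. This completes the induction.

By interpolation $X_k\to0$ in $C^{1,\alpha}$. In particular $\Psi_k$ is bi-Lipschitz for large $k$.
\end{proof}

We next transfer the Schauder estimate to $\bC$. Let $\cY(U_\rho)$ be the space of functionals $Y\mapsto\int f\cdot Y+g\cdot DY$ on compactly supported Lipschitz fields in $U_\rho$. With the norm $\inf(\|f\|_{L^\infty}+\|g\|_{0,\alpha})$, taken over all representations, it is a Banach space. The first variation of $(\id+X)(\bC)$ is
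\[
\cM(X)[Y]=\int_\bC DJ(I+DX)[DY].
\]
Since $C^{0,\alpha}$ is a Banach algebra, $\cM$ is an analytic map from a small ball of $C^{1,\alpha}$ fields into $\cY$. We have $\cM(0)=0$, because $\bC$ is stationary.

Given a $C^{0,\alpha}$ family $A$ of bilinear forms, write $L_AX[Y]=\int A[DX,DY]$. The derivative of $\cM$ at $0$ is $L:=L_{A_0}$, where $A_0=D^2J(I)$. For a cutoff $\zeta$ we have
\begin{equation}\label{eqn:commute}
L_A(\zeta X)[Y]=L_AX[\zeta Y]+\int A[X\otimes\nabla\zeta,DY]-A[DX,Y\otimes\nabla\zeta],
\end{equation}
and the last integral has norm at most $c\|A\|_{0,\alpha}\|\zeta\|_{1,\alpha}\|X\|_1$ in $\cY$.

\begin{prop}\label{prop:apriori}
There is a $\delta>0$ so that if $\|A-A_0\|_{0,\alpha}\leq\delta$, and $X\in\cG(U_4)$ has compact support in $U_3$, then
\[
\|X\|_{1,\alpha}\leq c\big(\|L_AX\|_{\cY(U_4)}+\|X\|_1\big).
\]
\end{prop}

\begin{proof}
Since $\|(L_A-L)X\|_\cY\leq c\delta\|X\|_{1,\alpha}$, we can assume $A=A_0$. Fix $\eps>0$. Around any point of $\overline{U_3}$ choose a chart $\phi$, on a model cone $K$, with $D\phi(0)=I$. In this chart $LX[Y]=\int_KD^2J(D\phi)[DX,DY]$.

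Let $\zeta$ be a cutoff supported in a small ball $B_s$ and equal to $1$ on $B_{s/2}$. Let $\nu_K$ be the normal of $K$. By Lemma \ref{lem:second-var} and \eqref{eqn:commute}, $v=\zeta X\cdot\nu_K$ solves \eqref{eqn:linear} on $K$. Its data are
\[
g=\big(D^2J(I)-D^2J(D\phi)\big)[D(\zeta X),\,\cdot\,],
\]
together with terms of norm at most $c(s)(\|LX\|_\cY+\|X\|_1)$. On $B_s$, both the coefficient in $g$ and $\pi_0-\nu_K\otimes\nu_K$ are $O(s^\beta)$ in $C^0$ and bounded in $C^{0,\alpha}$. So for $s$ small, Proposition \ref{prop:schauder} gives
\[
[\pi_0DX]_{\alpha;\phi(K\cap B_{s/2})}\leq\eps[DX]_\alpha+c(s)\big(\|LX\|_\cY+\|X\|_1\big).
\]
Cover $\overline{U_3}$ by finitely many such sets. H\"older quotients at distances above the Lebesgue number of the cover are bounded by $c(\eps)\|X\|_1$, so the same estimate holds globally. Combine it with \eqref{eqn:gauge-est} and take $\eps$ small.
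\end{proof}

\begin{corollary}\label{cor:interior}
After decreasing $\delta$, the following holds. Let $\|A-A_0\|_{0,\alpha}\leq\delta$, and let $\nu'$ be a sheetwise unit vector field with $\|\nu'-\nu\|_{0,\alpha}\leq\delta$. Suppose $W\in\cG(U_3)$ satisfies $L_AW[Y]=\int f\cdot Y$, where $|f|\leq\Lambda(1+|DW|)$ and $\Lambda\leq1$. Then
\[
\|W\|_{1,\alpha;U_2}\leq c\big(\|W\cdot\nu'\|_{L^2(U_3)}+\Lambda\big).
\]
\end{corollary}

\begin{proof}
Take $2\leq s<t\leq3$. Apply Proposition \ref{prop:apriori} to $\zeta W$, where $\zeta(|x|,y)$ is a cutoff between $U_s$ and $U_t$. By \eqref{eqn:commute},
\[
\|W\|_{1,\alpha;U_s}\leq c(t-s)^{-2}\big(\Lambda+\|W\|_{1;U_t}\big).
\]
For small $\delta$, \eqref{eqn:gauge-est} gives $\|W\|_{0;U_t}\leq c\|W\cdot\nu'\|_{0;U_t}$. Interpolate the $C^1$ norm of $W$ between $C^{1,\alpha}$ and $C^0$, and the $C^0$ norm of $W\cdot\nu'$ between $C^{0,\alpha}$ and $L^2$. For some $q(n,\alpha)$ and all $\eps\in(0,1)$ we get
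\[
\|W\|_{1;U_t}\leq\eps\|W\|_{1,\alpha;U_t}+c\eps^{-q}\|W\cdot\nu'\|_{L^2(U_3)}.
\]
Take $\eps$ to be a small multiple of $(t-s)^2$, and apply the absorption lemma.
\end{proof}

\section{The {\L}ojasiewicz inequality}\label{sec:loj}

We first move the weight $\varrho$ away from the axis, using a first variation identity of the kind introduced in \cite{Si:cyl}. Choose a smooth $\varphi\geq0$ supported in $(2/3,3/2)$, with $\int\varphi(s)s^{l-1}ds=1$. Regard $\varrho$ as a function of $(|x|,y)$, and put
\[
\tilde\varrho(x,y)=\varphi(|x|)\int_0^\infty\varrho(s,y)s^{l-1}ds.
\]

\begin{lemma}\label{lem:weight}
If $M$ is as in Theorem \ref{thm:main}, or $M=\bC$, then $|\int\varrho-\tilde\varrho\,d\mu_M|\leq c\,\psi(M)$.
\end{lemma}

\begin{proof}
The function $h(x,y)=\int_0^1(\varrho-\tilde\varrho)(\tau x,y)\tau^{l-1}d\tau$ is smooth and radial in $x$. It has compact support by the choice of $\tilde\varrho$, and it satisfies $lh+x\cdot Dh=\varrho-\tilde\varrho$. Writing $x$ also for the vector $(x,0)$, we get
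\[
\operatorname{div}_M(hx)=\varrho-\tilde\varrho+h|\nu_y|^2-(x\cdot\nu)(Dh\cdot\nu).
\]
On the support of $h$, both $|x\cdot\nu|$ and $|Dh\cdot\nu|$ are at most $c(|z\cdot\nu|+|\nu_y|)$. The integral of the left side is $O(\Lambda_M)$.
\end{proof}

For small fields $X$ on $U_2$, define
\[
\cA(X)=\int_{U_2}\tilde\varrho(z+X)J(I+DX).
\]
This is a $C^2$ functional of $X\in C^1$, and $\cA(0)=\theta_\bC(0)$ by Lemma \ref{lem:weight}.

Let $\cG_0\subset\cG(U_2)$ be the closed subspace of fields which are independent of $y$ and homogeneous of degree one. For small $X\in\cG_0$ the image $(\id+X)(\bC)$ is a cylindrical cone, so $D\tilde\varrho$ is tangent to it. Hence for every $C^1$ field $Y$,
\begin{equation}\label{eqn:dA}
|\cA'(X)Y|=\big|\cM(X)[\tilde\varrho(z+X)Y]\big|\leq c\|\cM(X)\|\,\|Y\|_1.
\end{equation}
Here and below $\|\cM(X)\|$ is the norm in $\cY(U_2)$. Integrating in $|x|$ and $y$ shows that, on $\cG_0$, $\cA$ is a constant multiple of $\int_\Sigma|\xi+X|^{-l}J(I+DX)$. So $\cA$ is analytic on $\cG_0$.

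\begin{prop}\label{prop:loj}
There is a $p\in(1,2)$ so that every sufficiently small $X\in\cG_0$ satisfies
\[
|\cA(X)-\cA(0)|^p\leq c\|\cM(X)\|^2.
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:apriori} and \eqref{eqn:commute} to $\zeta X$, where $\zeta(|x|,y)$ is a cutoff between $U_1$ and $U_2$. By homogeneity we get
\[
\|X\|_{1,\alpha}\leq c\big(\|LX\|_{\cY(U_2)}+\|X\|_1\big)\quad\forall X\in\cG_0.
\]
The embedding $C^{1,\alpha}\subset C^1$ is compact. So the kernel $\cK$ of $L$ on $\cG_0$ is finite-dimensional, and $L$ is bounded below on a closed complement $\cG_1$. By Lemma \ref{lem:left} there is a bounded linear map $\cR:\cY(U_2)\to\cG_1$ with $\cR L=\id$ on $\cG_1$.

Let $\Pi$ be the projection onto $\cK$ along $\cG_1$. The analytic map $\Phi=\Pi+\cR\circ\cM$ has $D\Phi(0)=\id$, so it has an analytic inverse near $0$. The function $a=\cA\circ\Phi^{-1}|_\cK$ is analytic in finitely many variables, and $\nabla a(0)=0$. By {\L}ojasiewicz's inequality \cite{Loj} there is a $p\in(1,2)$ with
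\[
|a(\kappa)-a(0)|^p\leq c|\nabla a(\kappa)|^2\quad\text{for small }\kappa\in\cK.
\]

Given a small $X\in\cG_0$, let $\kappa=\Pi X$ and $X'=\Phi^{-1}(\kappa)$. Since $\Phi(X)-\Phi(X')=\cR\cM(X)$, we have $\|X-X'\|_{1,\alpha}\leq c\|\cM(X)\|$. Consequently $\|\cM(X')\|\leq c\|\cM(X)\|$. Now \eqref{eqn:dA} and Taylor's formula give
\[
|\nabla a(\kappa)|\leq c\|\cM(X)\|,\qquad|\cA(X)-a(\kappa)|\leq c\|\cM(X)\|^2,
\]
and the Proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\psi=\psi(M)$, which we can assume is at most $1$. Let $X$ be given by Lemma \ref{lem:graph}, and let $\nu'$ be the normal of $M$ at $z+X(z)$. Then $\cA(X)=\int\tilde\varrho\,d\mu_M$, and
\begin{equation}\label{eqn:cmc}
\cM(X)[Y]=-\int H\,\bn(I+DX)\cdot Y.
\end{equation}
Here $H$ is the scalar mean curvature. It is locally constant on each oriented sheet, and $|H|\leq\Lambda_M$.

Let $X_s$ be either $e^{-s}X(e^sz)$, or the translate of $X$ by $s$ in the $y_i$ direction. For small $s$ we have $X_s\in\cG(U_3)$, and $X_s$ satisfies \eqref{eqn:cmc}, with $e^sH$ in place of $H$ in the first case. So $W_s=(X_s-X)/s$ satisfies the hypotheses of Corollary \ref{cor:interior}, with $\Lambda=c\Lambda_M$ and with $A$ the average of $D^2J$ between $I+DX$ and $I+DX_s$. As $s\to0$, $W_s$ converges uniformly to
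\[
Z_0=DX(z)z-X\qquad\text{or}\qquad Z_i=\del_{y_i}X.
\]
The derivatives of $\id+X$ are tangent to $M$, so $Z_0\cdot\nu'=-(z+X)\cdot\nu'$ and $Z_i\cdot\nu'=-\nu'_{y_i}$. We conclude that
\begin{equation}\label{eqn:Z}
\|Z_i\|_{1,\alpha;U_2}\leq c\,\psi^{1/2},\qquad i=0,\ldots,m.
\end{equation}

Let $\bar X\in\cG_0$ be the field which agrees with $X$ on $\Sigma\times\{0\}$. The derivatives of $e^{-t}X(e^t\xi,y)$ in $t$ and $y_i$ are $e^{-t}(Z_0-\sum_{i\geq1}y_iZ_i)$ and $e^{-t}Z_i$. Integrating along segments from $(t,y)=(0,0)$ and using \eqref{eqn:Z}, we get
\[
\|X-\bar X\|_{1,\alpha;U_2}\leq c\,\psi^{1/2}.
\]
With \eqref{eqn:cmc} this implies $\|\cM(\bar X)\|\leq c\,\psi^{1/2}$. Hence $|\cA(\bar X)-\cA(0)|^p\leq c\,\psi$ by Proposition \ref{prop:loj}, while $|\cA(X)-\cA(\bar X)|\leq c\,\psi$ by \eqref{eqn:dA} and Taylor's formula. Lemma \ref{lem:weight} completes the proof.
\end{proof}

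\section{Uniqueness}\label{sec:unique}

Let $M$ be a soap film, and $r_k=2^{-k}$. For $z\in\spt M$ and large $k$, set
\[
D_k(z)=r_k+r_k^{-n-2}\int_{B_{r_k}(z)}((w-z)\cdot\nu)^2\,d\mu_M(w),\qquad\sigma_k(z)=\sum_{j\geq k}D_j(z).
\]
Note that $D_{k+1}\leq2^{n+2}D_k$. The monotonicity formula \cite[\S17]{Si:gmt} gives
\[
\int_{B_r(z)}\frac{((w-z)\cdot\nu)^2}{|w-z|^{n+2}}\,d\mu_M(w)\leq e^{\Lambda_Mr}\theta_M(z,r)-\theta_M(z).
\]
So $\sigma_k$ is finite and decreases to $0$. Averaging the last inequality over $r\in[r_{k+9},r_{k+8}]$ gives
\begin{equation}\label{eqn:sigma}
\sigma_k(z)\leq cD_k(z)+c\,\Big|\int\varrho\,d\mu_{M_{z,r_{k+8}}}-\theta_M(z)\Big|.
\end{equation}
Constants in this section may depend on $M$ and $z$.

We measure the distance between varifolds by
\begin{equation}\label{eqn:dist}
\mathbf{d}(M',M'')=\sup\Big\{\Big|\int h\,d\mu_{M'}-\int h\,d\mu_{M''}\Big|:h\in C^1_c(B_1),\ |Dh|\leq1\Big\}.
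\end{equation}
Testing the first variation of $M_{z,r}$ with $h(w)w$ shows that
\[
r\frac{d}{dr}\int h\,d\mu_{M_{z,r}}=-\int(w\cdot\nu)(Dh\cdot\nu)\,d\mu_{M_{z,r}}+O(r).
\]
Therefore
\begin{equation}\label{eqn:speed}
\mathbf{d}(M_{z,r},M_{z,r_k})\leq cD_k(z)^{1/2}\quad\forall\,r_{k+1}\leq r\leq r_k.
\end{equation}
In particular, the tangent cone at $z$ is unique whenever $\sum_kD_k(z)^{1/2}<\infty$.

With Theorem \ref{thm:main} in hand, the first uniqueness theorem follows by the argument of \cite{Si:loj}.

\begin{proof}[Proof of Theorem \ref{thm:teaser}]
The cone $\bC$ is a Plateau cylinder with $m=0$, and $\theta_\bC(0)=\theta_M(0)$. If $r\to0$ along a sequence with $\mathbf{d}(M_{0,r},\bC)\to0$, then every subsequential limit is a cone which agrees with $\bC$ in $B_1$, and so equals $\bC$. Hence by Theorem \ref{thm:main} and \eqref{eqn:sigma} there is a $\delta>0$ such that, for large $k$,
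\[
\mathbf{d}(M_{0,r_k},\bC)<\delta\quad\Longrightarrow\quad\sigma_k^p\leq cD_k=c(\sigma_k-\sigma_{k+1}).
\]
For each such $k$, concavity gives
\begin{equation}\label{eqn:telescope}
\sigma_k^{1-p/2}-\sigma_{k+1}^{1-p/2}\geq(1-p/2)\sigma_k^{-p/2}D_k\geq D_k^{1/2}/c.
\end{equation}
By \eqref{eqn:speed}, $\bC$ is a limit along a subsequence of the $r_k$. So we can choose $k_0$ with both $\mathbf{d}(M_{0,r_{k_0}},\bC)$ and $\sigma_{k_0}$ as small as we like. Then \eqref{eqn:speed}, \eqref{eqn:telescope} and induction show that $\mathbf{d}(M_{0,r_k},\bC)<\delta$ for all $k\geq k_0$. Thus $\sum D_k^{1/2}<\infty$, the cone is unique, and $\mathbf{d}(M_{0,r},\bC)\leq c\sigma_k^{1-p/2}$ for $r\leq r_k$.

For the rate, note that $\sigma_{k+1}^{1-p}-\sigma_k^{1-p}\geq(p-1)\sigma_k^{-p}D_k\geq1/c$. Hence $\sigma_k\leq ck^{-1/(p-1)}$.

Finally, Lemma \ref{lem:graph} applies to $M_{0,r}$ for all small $r$, with $\delta\to0$ as $r\to0$. Its construction commutes with dilations, so the rescaled fields agree on overlaps. They form a single field $X$ near $0$ with $|X|/|z|+|DX|\to0$, and $\id+X$ is the required homeomorphism.
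\end{proof}

When $m\geq1$, the monotonicity formula at one point does not control $\nu_y$. We recover it from nearby points.

\begin{theorem}\label{thm:ae}
Let $M$ be a soap film, and let $\Gamma\subset\spt M$ be a countably $m$-rectifiable Borel set, where $1\leq m\leq n-3$. Suppose that, whenever a tangent cone at a point of $\Gamma$ is invariant along an $m$-plane, it is a Plateau cylinder with that plane as axis. Then $M$ has a unique tangent cone at $\haus^m$-a.e.\ point of $\Gamma$.
\end{theorem}

\begin{proof}
By rectifiability and Lusin's theorem, we can assume that $\Gamma$ is a compact subset of an embedded $C^1$ $m$-manifold, and that $\theta_M$ is continuous on $\Gamma$. In particular $\haus^m(\Gamma\cap B_r(w))\leq c_\Gamma r^m$ for all balls.

\textbf{Claim:} For a.e.\ $z\in\Gamma$ there is a $p(z)\in(1,2)$ with the following property. If a Borel set $G\subset\Gamma$ has density one in the manifold at $z$, then for large $k$
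\begin{equation}\label{eqn:average}
\sigma_k(z)^{p(z)}\leq cD_k(z)+cr_k^{-m}\int_{G\cap B_{r_k}(z)}D_k\,d\haus^m.
\end{equation}

Let $z$ be a density point of $\Gamma$, and let $V$ be the tangent plane of the manifold at $z$, with orthonormal basis $e_1,\ldots,e_m$. By upper semicontinuity, each tangent cone at $z$ has density at least $\theta_M(z)$ along $V$. It is therefore invariant along $V$, and so is a Plateau cylinder. The tangent cones at $z$ form a compact set, which is covered by finitely many of the neighborhoods in Theorem \ref{thm:main}. So there are $p(z)$ and $c$ such that \eqref{eqn:main} holds for $M_{z,r}$, with $\theta_M(z)$ in place of $\theta_\bC(0)$, for all small $r$. By applying a small rotation, we may moreover compute $\psi$ with respect to any axis $V'$ in a fixed neighborhood of $V$.

Take $r=r_{k+8}$, and fix a small $\eps>0$. For large $k$ each set $G\cap B_{\eps r}(z+re_i)$ has measure at least $(\eps r)^m/c$. Choose a point $z_i$ in it at which $D_k$ does not exceed its average. Let $V'$ be the span of the $z_i-z$. Since $(z_i-z)\cdot\nu=(w-z)\cdot\nu-(w-z_i)\cdot\nu$, and $B_{128r}(z)\subset B_{r_k}(z_i)$, we have
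\[
\psi(M_{z,r})\leq cD_k(z)+c\sum_{i=1}^mD_k(z_i).
\]
Together with \eqref{eqn:sigma} this proves the Claim.

\vspace{5mm}

For a rational $q\geq0$ and an integer $N$, let $G=\{z\in\Gamma:\sum_kk^qD_k(z)\leq N\}$. By Fubini's theorem,
\[
\int_G\sum_kk^qr_k^{-m}\int_{G\cap B_{r_k}(z)}D_k\,d\haus^m\,d\haus^m(z)\leq c_\Gamma N\haus^m(G)<\infty.
\]
So by \eqref{eqn:average}, $\sum_kk^q\sigma_k(z)^{p(z)}<\infty$ for a.e.\ $z\in G$. There are countably many sets $G$, and $\sigma_k$ is decreasing. Hence a.e.\ $z\in\Gamma$ satisfies, for every rational $q\geq0$,
\[
\sum_kk^qD_k(z)<\infty\quad\Longrightarrow\quad\sigma_k(z)=O\big(k^{-(1+q)/p(z)}\big).
\]
Summing over dyadic blocks of $k$, the right side implies $\sum_kk^{q'}D_k(z)<\infty$ for every $q'<(1+q)/p(z)$.

Fix such a $z$, and let $q_*$ be the supremum of the $q$ for which $\sum_kk^qD_k(z)$ converges. The series converges for $q=0$, and we have just shown that $q_*\geq(1+q_*)/p(z)$. Thus $q_*\geq1/(p(z)-1)>1$. The Cauchy-Schwarz inequality now gives $\sum_kD_k(z)^{1/2}<\infty$, and the tangent cone at $z$ is unique.
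\end{proof}

\section{Analyticity}

Translations along the spine of $\bT\times\R^{n-2}$ preserve the linear problem, so Proposition \ref{prop:schauder} can be applied to derivatives of every order in those directions. We control the constants by the classical method of majorants.

\begin{theorem}\label{thm:analytic}
Suppose a soap film $M$ has a multiplicity-one tangent cone $K=\bT\times\R^{n-2}$ at $0$. Then near $0$ the points of $M$ of type $2$ form a real analytic submanifold.
\end{theorem}

\begin{proof}
Each sheet of $K$ has the form $\{(s_1e+s_2e',y):s_1,s_2\geq0\}$, where $e,e'$ are unit vectors along two rays of $\bT$. Let $Q_\rho\subset K$ be the set where $s_1,s_2,|y|<\rho$. Given a compatible $v$, define an $\R^3$-valued field $X=\cE v$ in three steps.
\begin{enumerate}
\item $X(0,y)$ is the vector whose six normal components are given by $v(0,y)$.
\item $X(se,y)$ has the three normal components $v(se,y)$, and has $e$-component $X(0,y)\cdot e$.
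\item On a sheet, $X$ has normal component $v$, and its tangential part is that of the extension \eqref{eqn:coons} of its boundary values.
\end{enumerate}
The operator $\cE$ is linear and commutes with translations in $y$. Its image is described by \eqref{eqn:gauge}, with the exact normal projections. So after rescaling, the proof of Lemma \ref{lem:graph} represents $M$ near $0$ as the image of $Q_3$ under $\id+X$. Here $X=\cE v$, and $\|X\|_{1,\alpha}+\Lambda_M\leq\delta$ with $\delta$ as small as we like. By \eqref{eqn:cmc} and Lemma \ref{lem:second-var}, $v$ solves with data
\[
f=F(DX),\qquad g=G(DX).
\]
On each sheet $F$ and $G$ are analytic. For some $B$, the $C^{0,\alpha}$ norms of $D^iF(DX)$ and $D^iG(DX)$ are at most $c\delta$ when $i=1$, and at most $i!B^i$ when $i\geq2$.

Use the algebra norms $|u|_{\rho,d}=\|u\|_{0;Q_\rho}+d^\alpha[u]_{\alpha;Q_\rho}$. From the definition of $\cE$, the quantities $|D\cE w|_{\rho,d}$ and $|\nabla w|_{\rho,d}$ are comparable. Suppose $w$ solves with data $(f,g)$ in $Q_{\rho+d}$, where $1/2\leq\rho<\rho+d\leq3$. Apply Proposition \ref{prop:schauder} in balls of radius $d/c$, and interpolate $\|\nabla w\|_0$. For every $\eps>0$ we get
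\begin{equation}\label{eqn:scaled}
|D\cE w|_{\rho,d}\leq\eps|D\cE w|_{\rho+d,d}+c\big(|g|_{\rho+d,d}+\|f\|_{0;Q_{\rho+d}}\big)+c(\eps)d^{-1}\|w\|_{0;Q_{\rho+d}}.
\end{equation}

We first check that all derivatives of $v$ in $y$ are locally $C^{1,\alpha}$ in $Q_3$. Suppose this holds up to some order, and let $w$ be a difference quotient of a derivative of that order. On $Q_R$, $2\leq R<3$, its data are linear in $D\cE w$ with coefficients of size $c\delta$, up to terms which are bounded uniformly in the increment. Take $\rho=R-h$ and $d=h/2$ in \eqref{eqn:scaled}, multiply by $h$, and take the supremum over $0<h\leq1$. For $\eps$ and $\delta$ small, independently of the order, the terms in $D\cE w$ are absorbed. So the difference quotients are locally bounded in $C^{1,\alpha}$, as required.

Now let $\del$ be the derivative in any unit direction along the spine, and set
\[
a_k=\sup_{0<h\leq1/2}\frac{h^k}{k!}|\del^kDX|_{1-h,h/k}<\infty.
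\]
For $k\geq2$ apply \eqref{eqn:scaled} to $w=\del^kv$, with $\rho=1-h$ and $d=h/k$. Put $h'=h-d$, so that $d=h'/(k-1)$ and $(h/h')^k\leq4$. Then $|\del^jDX|_{\rho+d,d}$ is at most $j!a_j(h')^{-j}$ for $j<k$, and at most $2k!a_k(h')^{-k}$ for $j=k$. Also $|w|\leq|\del^{k-1}DX|$. Expanding $\del^kf$ and $\del^kg$ by the chain rule, we obtain
\[
a_k\leq c(\eps+\delta)a_k+c(\eps)a_{k-1}+c\sum_{i\geq2}B^i\sum_{\substack{j_1+\cdots+j_i=k\\j_1,\ldots,j_i\geq1}}a_{j_1}\cdots a_{j_i}.
\]
Absorb the first term. By induction, $a_k$ is at most the $k$-th coefficient of the power series $u(t)$ determined by
\[
u=a_1t+c\,tu+c\,\frac{B^2u^2}{1-Bu},\qquad u(0)=0.
\]
This series converges near $0$ by the analytic implicit function theorem. Hence $a_k\leq c^k$, uniformly in the direction. It follows that $y\mapsto X(0,y)$ is analytic near $0$, and its graph is the set of points of type $2$.
\end{proof}

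\section{Minimizers}\label{sec:minz}

Let $M$ be as in Theorem \ref{thm:minz}. We recall the following from \cite[Theorem 1.3]{CES} and its proof, which rest on \cite{Alm,Tay,NV}.
\begin{enumerate}
\item[(a)] $M$ has bounded mean curvature and a cycle structure.
\item[(b)] Each non-zero iterated tangent cone of $M$ which is invariant along an $(n-2)$-plane is a multiplicity-one model cone.
\item[(c)] The decomposition \eqref{eqn:strata} holds. The tangent cone at a point of $M_{n-j}$, $j=0,1,2$, is unique and is a model cone of type $j$. The set $M_{n-3}$ is relatively closed and countably $(n-3)$-rectifiable.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:minz}]
The sheets of a minimizing cluster have constant mean curvature, and those of a size-minimizer are minimal. So $M$ is a soap film, by (a).

Let $\bC$ be a tangent cone which is invariant along an $(n-3)$-plane. At a point off that plane, any tangent cone of $\bC$ is also invariant in the radial direction, so by (b) it is a model cone. Thus $\bC$ is a Plateau cylinder with $m=n-3$.

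When $n=3$ this applies to every tangent cone, so Theorem \ref{thm:teaser} holds at every point. By Lemma \ref{lem:graph}, a punctured neighborhood of each point is covered by charts, so $M_0$ is discrete. This proves (1), and also (2) for $n=3$. When $n\geq4$, (2) follows from (c) and Theorem \ref{thm:ae} with $\Gamma=M_{n-3}$. Part (3) follows from (c) and Theorem \ref{thm:analytic}.
\end{proof}

\section{Appendix: Left inverses in H\"older spaces}

An a priori estimate gives closed range, but in a general Banach space it does not give a left inverse. In H\"older spaces it does.

\begin{lemma}\label{lem:left}
Let $\cG_1\subset\cG_0$ be a closed subspace of finite codimension, and let $L$ be a bounded linear map from $\cG_1$ to a Banach space $\cY$. If $\|X\|_{1,\alpha}\leq c\|LX\|$ on $\cG_1$, then $L$ has a bounded linear left inverse.
\end{lemma}

\begin{proof}
Call a Banach space $E$ a retract of $F$ if there are bounded linear maps $E\to F\to E$ whose composition is the identity. Clearly $\cG_1$ is a retract of $\cG_0$.

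Next, $\cG_0$ maps to $\bigoplus_jC^{1,\alpha}(\Sigma_j;\R^{l+1})$ by restriction. Conversely, given $(X_0,X_1,X_2)$ in this sum, define $X$ on $\Sigma_2,\Sigma_1,\Sigma_0$ in turn by
\[
X=\cE_jX+N_j(X_j-\cE_jX_j).
\]
The first term uses only values already defined, and the second vanishes on $\del\Sigma_j$. So $X$ is continuous on $\Sigma$ and satisfies \eqref{eqn:gauge}. If the $X_j$ are the restrictions of an element of $\cG_0$, we recover that element. Thus $\cG_0$ is a retract of the sum.

By a partition of unity and reflection, the sum is a retract of a finite sum of spaces $C^{1,\alpha}(\R^d)$. For $d\geq1$ each of these is isomorphic to $\ell^\infty$, by the wavelet characterization of H\"older spaces \cite[Chapter 6]{Mey}. Hence there are bounded maps $\iota:\cG_1\to\ell^\infty$ and $P:\ell^\infty\to\cG_1$ with $P\iota=\id$.

The map $\iota L^{-1}:L(\cG_1)\to\ell^\infty$ is bounded. Extend each of its coordinates to $\cY$ by the Hahn-Banach theorem, and compose the result with $P$.
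\end{proof}

\end{document}
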